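\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\db}{\overline\partial}
\newcommand{\K}{\mathcal K}

\begin{document}
\title{Inverse problem by far-field data at one energy for elliptic systems in the plane: uniqueness under the optimal decay condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the determination of a weakly coupled elliptic system in the plane from its scattering amplitude at one positive energy. The amplitude is known only on arbitrary infinite sets of incident and observation directions. We prove that these data determine all three coefficient matrices up to gauge if the coefficients are $O(e^{-\omega(|x|)})$ and $\int^\infty\omega(r)r^{-2}dr=\infty$. Uniqueness fails, for complex coefficients, when the integral converges. In particular, every bounded, exponentially decaying real potential in two dimensions is determined by its amplitude at one energy, with no smallness assumption.
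\end{abstract}

\section{Introduction}

Fix $k>0$ and $N\ge1$. We identify $x\in\mathbb R^2$ with $z=x_1+ix_2$ and write $\partial=\partial_z$, $\db=\partial_{\overline z}$. Consider the system
\begin{equation}\label{sys}
Lu=\Delta u+k^2u+Wu=0\quad\mbox{in }\mathbb R^2,\qquad W=2A\partial+2B\db+Q,
\end{equation}
where $A,B,Q$ are complex $N\times N$ matrix functions. Imanuvilov and Yamamoto \cite{IY} studied this system in a bounded domain, with Cauchy data on an arbitrary subboundary. Here the coefficients extend over the whole plane, and sets of directions at infinity take the place of the subboundary.

A {\it weight} is a concave function $\omega\in C^1[0,\infty)$ such that $\omega(0)=0$ and $r\omega'(r)$ increases strictly to infinity. For large $r$ it may be $r$, $r/\log r$, $r/\log^2r$ or $\sqrt r$, up to an additive constant. We write $L\in\mathcal A_\omega$ if $A,B$ are Lipschitz, $Q$ is measurable and, for some $c,C>0$,
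\begin{equation}\label{decay}
|A|+|\nabla A|+|B|+|\nabla B|+|Q|\le Ce^{-c\omega(|x|)}.
\end{equation}

Let $G^+$ be convolution with $-\frac i4H_0^{(1)}(k|x|)$. A function $f$ is {\it rapidly decreasing} if $(1+|x|)^mf\in L^2$ for all $m$, and functions of the form $G^+f$ with such $f$ are {\it outgoing}. We call $L$ {\it nonresonant} if (\ref{sys}) has no nonzero outgoing solution. Then for each $\theta'\in S^1$ there is a unique matrix solution $u$ such that $u-e^{ik\theta'\cdot x}I$ is outgoing, and
$$
u=e^{ik\theta'\cdot x}I+\frac{e^{i\pi/4}e^{ik|x|}}{\sqrt{8\pi k|x|}}\,u^\infty\Big(\frac x{|x|},\theta'\Big)+o(|x|^{-1/2}),
\qquad u^\infty(\theta,\theta')=\int e^{-ik\theta\cdot x}Wu\,dx .
$$
Our inverse problem is the following: {\it given two sets $\Gamma,\Gamma'\subset S^1$, find $A,B,Q$ from the scattering amplitude $u^\infty$ on $\Gamma\times\Gamma'$.}

There is a gauge invariance. Let $F$ be an everywhere invertible matrix function with
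\begin{equation}\label{gauge}
|F-I|+|\nabla F|+|\nabla^2F|\le Ce^{-c\omega(|x|)}
\end{equation}
for some $c>0$. Multiplication by $F$ changes a solution of polynomial growth by a function that decreases rapidly together with two derivatives. Hence $F^{-1}LF$ is nonresonant when $L$ is, and it has the same amplitude. Our main result says that there is no other ambiguity.

\begin{theorem}\label{main}
Let $\omega$ be a weight with
\begin{equation}\label{qa}
\int_1^\infty\frac{\omega(r)}{r^2}\,dr=\infty .
\end{equation}
Let $L_1,L_2\in\mathcal A_\omega$ be nonresonant, and let $\Gamma,\Gamma'$ be infinite subsets of $S^1$. If $u_1^\infty=u_2^\infty$ on $\Gamma\times\Gamma'$, then there is an everywhere invertible $F$ satisfying (\ref{gauge}) such that $L_1=F^{-1}L_2F$. That is,
\begin{equation}\label{first}
2\db F=FA_1-A_2F,\qquad 2\partial F=FB_1-B_2F,
\end{equation}
\begin{equation}\label{zero}
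FQ_1=\Delta F+2A_2\partial F+2B_2\db F+Q_2F .
\end{equation}
\end{theorem}

For compactly supported coefficients the scattering problem is equivalent to a boundary value problem, and much is known. Bukhgeim \cite{Bu} recovered a scalar potential from full Cauchy data by means of quadratic phases. Data on an arbitrary subboundary were treated in \cite{IUY,GT}, and systems in \cite{AGTU,IY,IY2}. The recent preprint \cite{OA} obtains uniqueness from one boundary patch in higher dimensions. These arguments need either a bounded domain or an open set on which the two operators agree.

Without compact support, the rate of decay matters. In dimension three and higher, exponential decay is enough \cite{N2,ER,UV}. In the plane, Novikov \cite{N1} proved uniqueness for small exponentially decaying potentials. Grinevich and Novikov \cite{GN} showed that a nonzero real exponentially decaying potential cannot have zero amplitude, and they constructed real Schwartz potentials that do. For two general potentials, the best result known to us is that of Guillarmou, Salo and Tzou \cite{GST}. It treats scalar $C^{1,\alpha}$ potentials that are $O(e^{-\gamma|x|^2})$ for every $\gamma$. As far as we know, the planar problem has remained open between exponential and Gaussian decay, even for real scalar potentials. Theorem \ref{main} closes this gap and also allows slower decay, such as $e^{-|x|/\log|x|}$.

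Quadratic phases grow too fast to be paired with an exponential tail, so we use only the linear phases of Faddeev \cite{Fa} and their $\db$-equation in the spectral parameter \cite{GM,N1}. For large coefficients, the standard obstacle to this approach is the set of exceptional parameters at which Faddeev's solutions do not exist; see \cite{LNV}. We show that a finite-rank change of Faddeev's kernel always removes the exception locally. The data then identify the solutions of the two systems for every value of the parameter. This identification takes the differential of a family of fundamental solutions of $L_1$ to a closed one-form, and Stokes' theorem gives an identity from which $F$ can be read off. The identity resembles the bilinear identity of soliton theory \cite{DJKM}. A kernel solving one equation in each variable is also central to \cite{OA}, where it is constructed differently.

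As in \cite{IY}, knowing one of the three matrices removes the gauge.

\begin{corollary}\label{corA}
Under the assumptions of Theorem \ref{main}, suppose that $A_1=A_2$, or $B_1=B_2$, or $Q_1=Q_2$. Then $L_1=L_2$.
\end{corollary}

{\bf Proof.} Put $U=F-I$. If $A_1=A_2$, then $2\db U=UA_1-A_1U$, and $U=0$ by Proposition \ref{CR} below. The case $B_1=B_2$ is symmetric. If $Q_1=Q_2$, then (\ref{zero}) gives $|\Delta U|\le Ce^{-c\omega}(|U|+|\nabla U|)$. After the inversion $z\mapsto1/z$, we have $|\Delta U|\le C(|U|+|\nabla U|)$ near the origin, where $U$ vanishes to infinite order. The strong unique continuation theorem \cite{Ar} gives $U=0$. $\blacksquare$

\begin{corollary}\label{corB}
Let $V_1,V_2$ be measurable real functions on $\mathbb R^2$, or Hermitian matrix functions, with $|V_j|\le Ce^{-c|x|}$ for some $c>0$. If the amplitudes of $-\Delta+V_j$ at one energy $k^2>0$ agree on a product of two infinite sets of directions, then $V_1=V_2$.
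\end{corollary}

{\bf Proof.} By Green's formula, an outgoing solution of a self-adjoint equation has zero far field. It is therefore rapidly decreasing, and it vanishes by the classical argument of \cite[Section 14.7]{Ho}, whose Carleman estimate applies to each component. So both operators are nonresonant. Apply Corollary \ref{corA} with $\omega(r)=r$. $\blacksquare$

Condition (\ref{qa}) cannot be weakened.

\begin{theorem}\label{sharp}
If a weight $\omega$ does not satisfy (\ref{qa}), then for every $N$ there is a nonresonant $L\in\mathcal A_\omega$ with $A=B=0$, $Q\neq0$ and $u^\infty\equiv0$. It is not gauge equivalent to $\Delta+k^2$.
\end{theorem}

{\bf Proof.} We use a potential with one-sided spectrum, as in \cite{LM}. By Ingham's theorem \cite{In}, there is $g\ne0$ on $\mathbb R$ with $|g(s)|\le e^{-\omega(|s|)}$ and $\operatorname{supp}\widehat g\subset[-k,k]$. Put $Q=\epsilon e^{4ikx_1}g(x_1)g(x_2)I$. Since $\omega$ is subadditive, (\ref{decay}) holds. For small $\epsilon$, the norm of $QG^+$ on $(1+|x|)^{-2}L^2$ is less than one. So $L$ is nonresonant and
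$$
Qu=\sum_{m\ge0}(-QG^+)^mQe^{ik\theta'\cdot x}.
$$
The Fourier transform of each term is supported in $\{\xi_1\ge2k\}$, hence $u^\infty=0$. Finally, when $A_j=B_j=0$, equations (\ref{first}) force $F=I$. $\blacksquare$

{\bf Remark.} This example is complex. For real potentials, uniqueness fails in the Schwartz class by \cite{GN}, but we do not prove that (\ref{qa}) is necessary.

\section{Preliminary results}

{\bf Notations.} Put $L_0=\Delta+k^2$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. The point $y\in\mathbb R^2$ is identified with $w=y_1+iy_2$. We use the bilinear pairing $(u,f)=\int uf\,dx$, with $u$ a row. The transpose $L^t$ also satisfies (\ref{decay}). After multiplying $\omega$ by a constant, we assume $c=4$ in (\ref{decay}). Put $\rho=e^{-\omega(|x|)}$, which decays faster than every power of $|x|$, and define
$$
Y=\rho^2L^2,\qquad Z=\rho^{-2}L^2,\qquad X=\{u:\ u,\nabla u\in Z\},
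$$
$$
\mathcal R=\{u:\ \langle x\rangle^mu\in H^2\ \mbox{for all }m\}.
$$
Then $Z$ is the dual of $Y$, and $W:X\to Y$ is bounded. A function is {\it tempered} if it lies in $\langle x\rangle^mL^2$ for some $m$. By elliptic regularity, tempered solutions of $Lu=0$ or $L^tu=0$ are $C^1$ and have tempered derivatives up to order two. The same holds after conjugation by a real linear exponential.

By Schur's test and truncation, an operator whose kernel is bounded by
\begin{equation}\label{kernel}
C\langle x\rangle^m\langle y\rangle^m(1+|x-y|^{-3/2})
\end{equation}
is compact from $Y$ to $Z$, and its values are tempered. In particular, if $L$ is nonresonant, then $1+WG^+$ is invertible on $Y$ and $1+G^+W$ is invertible on $X$. From now on we assume (\ref{qa}).

Let $M_m=\sup_{r\ge0}r^me^{-\omega(r)}$. A smooth Banach-valued function $\Phi$ on an interval is {\it of class $\mathcal M$} if locally $\|\Phi^{(m)}\|\le C^{m+1}M_m$ for all $m$.

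\begin{proposition}\label{DC}
The class $\mathcal M$ contains the analytic functions. It is closed under products and under inversion of invertible operator-valued functions. A function of class $\mathcal M$ that vanishes to infinite order at one point, possibly an endpoint, vanishes identically.
\end{proposition}

{\bf Proof.} Taking $r=m$ gives $m^m\le C^mM_m$, which proves the first assertion. Put $N_m=M_m/m!$. Since $\omega$ is subadditive and $r^js^l/(j!\,l!)\le(r+s)^{j+l}/(j+l)!$, we have $N_jN_l\le N_{j+l}$. Closure under products follows from Leibniz' rule. If $a_m$ and $b_m$ are the Taylor coefficients of $\Phi$ and $\Phi^{-1}$, then $b_m=-a_0^{-1}\sum_{j=1}^ma_jb_{m-j}$. Induction gives $\|b_m\|\le C_1^{m+1}N_m$.

The sequence $M_m$ is logarithmically convex. By the Denjoy--Carleman theorem \cite[Chapter IV]{Ko}, the last assertion holds if $\int^\infty r^{-2}\log\sup_m(r^m/M_m)\,dr=\infty$. For large $r$, let $m$ be the integer part of $r\omega'(r)$. The supremum defining $M_m$ is attained at the point $r_m\le r$ where $r_m\omega'(r_m)=m$. Moreover $\omega(r)-\omega(r_m)\le(m+1)\log(r/r_m)$. Thus $\log(r^m/M_m)\ge\omega(r)-\log r-C$, and (\ref{qa}) applies. $\blacksquare$

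For $s\in\mathbb C\setminus\{0\}$, the function
$$
e_s(z)=\exp\Big(sz-\frac{k^2}{4s}\overline z\Big)
$$
solves $L_0e_s=0$. Our spectral parameter ranges over $\Lambda=\{\lambda\in\mathbb C:|\lambda|\ge k/2\}$. We abbreviate $e=e_\lambda$ and put
$$
E=|e_\lambda|=\exp\Big(\Big(1-\frac{k^2}{4|\lambda|^2}\Big)\operatorname{Re}\lambda z\Big)=e^{-\eta\cdot x}.
$$
The map $\lambda\mapsto\eta$ takes the interior of $\Lambda$ bijectively onto $\mathbb R^2\setminus\{0\}$. On $\partial\Lambda$ we have $E=1$, and $e_\lambda$ is an ordinary plane wave. The spaces $EX,EY,EZ$ carry the norms of $E^{-1}u$ in $X,Y,Z$.

For $z\ne0$, let $\gamma$ be the path that comes from infinity along the ray $sz<0$ to the circle $|s|=|\lambda|$, and then follows a shortest arc to $\lambda$. Faddeev's kernel can be written as
$$
G_\lambda(z)=\frac1{2\pi}\operatorname{Re}J_1,\qquad J_m=\int_\gamma e_s(z)s^{-m}ds .
$$

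\begin{proposition}\label{Fad}
We have $L_0G_\lambda=\delta$ and $G_\lambda(-z)=G_{-\lambda}(z)$. The differential in $\lambda$ is
\begin{equation}\label{dG}
dG_\lambda=\frac1{4\pi}\Big(e\,\frac{d\lambda}\lambda+\overline e\,\frac{d\overline\lambda}{\overline\lambda}\Big).
\end{equation}
Locally uniformly in $\lambda\in\Lambda$, we have $|G_\lambda|+|\nabla G_\lambda|\le CE(1+|z|^{-1})$. Uniformly in $\lambda\in\Lambda$,
\begin{equation}\label{Gas}
\Big|\partial G_\lambda-\frac e{4\pi z}\Big|\le\frac{CE}{|\lambda|},\qquad
\Big|G_\lambda-\frac1{2\pi}\operatorname{Re}\frac e{\lambda z}\Big|\le\frac{CE}{|\lambda|^{3/2}}(1+|z|^{-3/2}).
\end{equation}
\end{proposition}

{\bf Proof.} The residue of $e_s(z)/s$ at $s=0$ is real. Hence $\operatorname{Re}J_1$ does not depend on how the path winds around the origin, and we may freeze the path when differentiating in $z$. This gives $L_0G_\lambda=0$ for $z\neq0$, formula (\ref{dG}), and
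$$
4\pi\,\partial G_\lambda=J_0-\tfrac{k^2}4\overline{J_2}.
$$
As $z\to0$, we have $G_\lambda=\frac1{2\pi}\log|z|+O(1)$, so $L_0G_\lambda=\delta$. The symmetry follows from $e_s(-z)=e_{-s}(z)$.

On $\gamma$ we have $|e_s|\le Ee^{-(|s|-|\lambda|)|z|}$. This proves the locally uniform bound, and also $|J_m|\le CE|\lambda|^{1-m}$ for $m\ge2$. Integration by parts gives
$$
J_m=\frac e{\lambda^mz}+\frac mzJ_{m+1}-\frac{k^2\overline z}{4z}J_{m+2}.
$$
The case $m=0$ gives the first estimate in (\ref{Gas}). The case $m=2$, combined with $|J_2|\le CE/|\lambda|$, gives $|J_2|\le CE(|\lambda|^{-3/2}|z|^{-1/2}+|\lambda|^{-3})$. The case $m=1$ then gives the second estimate. $\blacksquare$

For $p=0,1,2,\dots$, put
$$
e^{(p)}=\partial_\lambda^pe_\lambda,\qquad e_*^{(p)}=(-\partial_\lambda)^pe_\lambda^{-1},\qquad
e^{(\overline p)}=\overline{e^{(p)}},\qquad e_*^{(\overline p)}=\overline{e_*^{(p)}}.
$$
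The indices $a,b$ run over all symbols $p$ and $\overline p$. Let $\mathcal F_\lambda$ be the span of the $e^{(a)}$ with coefficients in $\mathbb C^N$. An {\it admissible kernel} is a finite sum
\begin{equation}\label{H}
H(x,y)=G_\lambda(x-y)+\sum_{a,b}e^{(a)}(x)\,c_{ab}(\lambda)\,e_*^{(b)}(y),
\end{equation}
where the matrices $c_{ab}$ are smooth in $\lambda$. We use the same letters for kernels and operators. The operator $H:EY\to EX$ is compact, and Green's formula gives
\begin{equation}\label{green}
L_0Hf=f\quad(f\in EY),\qquad HL_0v=v,\quad (e_*^{(b)},L_0v)=0\quad(v\in E\mathcal R).
\end{equation}

\begin{proposition}\label{reg}
The functions
$$
E^{-1}WHE\in\mathcal L(Y),\qquad E^{-1}We^{(a)}\in Y,\qquad Ee_*^{(b)}\in Z
$$
are smooth in $\lambda\in\Lambda$, up to the boundary. If the $c_{ab}$ are constant, these functions are of class $\mathcal M$ on every ray $\lambda=te^{i\vartheta}$, $t\ge k/2$. The plane wave $e^{ik\theta\cdot x}\in X$ is of class $\mathcal M$ in the angle $\theta$.
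\end{proposition}

{\bf Proof.} By (\ref{dG}), each $\lambda$-derivative of $E^{-1}G_\lambda$ and $E^{-1}\nabla G_\lambda$ is bounded by a polynomial times $1+|z|^{-1}$. Smoothness follows from (\ref{kernel}).

Fix a ray and $t_0\ge k/2$. Integrating (\ref{dG}) from $t_0$, we extend these two kernels holomorphically to a disc $|t-t_0|<\delta$, with the bound $C(1+|z|^{-1})e^{C|t-t_0||z|}$. Cauchy's estimate on the circle of radius $\delta m/(2(m+|z|))$ bounds their $m$-th derivatives at $t_0$ by $C^{m+1}(m+|z|)^m(1+|z|^{-1})$. The constants are locally uniform in $t_0$. Now
$$
(m+|x-y|)^m\rho(x)\rho(y)\le C^mM_m ,
$$
and the remaining factor $\rho(x)\rho(y)(1+|x-y|^{-1})$ is the kernel of a bounded operator on $L^2$. This proves the assertion for $E^{-1}WG_\lambda E$. The exponentials and their derivatives obey the same holomorphic bound, with a fixed polynomial in place of $1+|z|^{-1}$. They are treated in the same way. $\blacksquare$

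The next proposition describes the sources that produce no wave at infinity.

\begin{proposition}\label{div}
Let $\lambda\in\Lambda$ and $f\in EY$. If $(e_*^{(b)},f)=0$ for all $b$, then $G_\lambda f\in E\mathcal R$.
\end{proposition}

{\bf Proof.} By (\ref{green}) it suffices to find $v\in E\mathcal R$ with $L_0v=f$. Let $g$ be the Fourier transform of $E^{-1}f$. All its derivatives lie in $L^2$. The symbol of $E^{-1}L_0E$ is $P(\xi)=k^2-(\xi+i\eta)\cdot(\xi+i\eta)$, so we have to show that $g/P$ is smooth.

Suppose $\eta\ne0$. Then $P$ has two real zeros $\pm\xi_0$, where $e=Ee^{i\xi_0\cdot x}$. Near them $|P|\ge c|\xi\mp\xi_0|$. The complex curve $P=0$ is parametrized near $\xi_0$ by the relation $e_s=Ee^{i\xi(s)\cdot x}$. The conditions $(e_*^{(p)},f)=0$ say that the Taylor series of $g$ at $\xi_0$ vanishes on this curve, so the series is divisible by $P$. By Borel's lemma, $g$ is a smooth multiple of $P$ plus a function flat at $\xi_0$. Hence $g/P$ is smooth there. The indices $\overline p$ give the same conclusion at $-\xi_0$.

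If $\eta=0$, the restriction of $g$ to the circle $|\xi|=k$ is of class $\mathcal M$ and is flat at a point. It therefore vanishes, and $g/P$ is smooth. $\blacksquare$

We write $\db^{-1}$ for the operator with kernel $1/(\pi(z-w))$.

\begin{proposition}\label{CR}
{\bf A)} If $f$ is rapidly decreasing and $(w^q,f)=0$ for all $q\ge0$, then $\db^{-1}f$ is rapidly decreasing.

{\bf B)} If $|A|\le C\rho$, every rapidly decreasing solution of $(2\db+A)v=0$ is zero.
\end{proposition}

{\bf Proof.} In A), we have $z^m\db^{-1}f=\db^{-1}(w^mf)$ for every $m$. For B), let $D$ be a small disc or the exterior of a large disc. Iteration in $L^\infty$ solves $\alpha=I-\frac12\db^{-1}(1_DA\alpha)$ with $|\alpha-I|\le\frac12$. The function $\alpha^{-1}v$ is holomorphic in $D$. Thus $v$ vanishes near infinity, and then everywhere. $\blacksquare$

\begin{proposition}\label{rank}
Let $K$ be compact on a Hilbert space $\mathcal H$, and let $\mathcal E\subset\mathcal H$ and $\mathcal E^*\subset\mathcal H^*$ be subspaces. Assume that:

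(i) no nonzero element of $\ker(1+K)$ is annihilated by $\mathcal E^*$;

(ii) no nonzero functional annihilates both $\mathcal E$ and the range of $1+K$.

\noindent Then $1+K+\sum f_i\otimes\ell_i$ is invertible for some finite families $f_i\in\mathcal E$ and $\ell_i\in\mathcal E^*$.
\end{proposition}

{\bf Proof.} Choose $\ell_i$ whose restrictions form a basis of the dual of the kernel. Choose $f_i$ that form a basis of a complement of the range. The two families have the same size because the index is zero. The resulting operator is injective, hence invertible. $\blacksquare$

We shall need corrections that work for two operators at once. If the coefficients $c$ work for the first operator and $\widetilde c$ for the second, then $c+\tau(\widetilde c-c)$ works for both when $\tau\in\mathbb C$ avoids a discrete set. This is the analytic Fredholm theorem.

Next we consider large $\lambda$. All remainders are uniform in $\arg\lambda$.

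\begin{proposition}\label{large}
Let $L_1,L_2\in\mathcal A_\omega$. There are kernels
$$
\K=\frac1{\pi(z-w)}+\sum c_{pq}z^pw^q,\qquad
\K'=\frac1{\pi(\overline z-\overline w)}+\sum c'_{pq}\overline z^p\overline w^q,
$$
with finitely many constant matrices $c_{pq},c'_{pq}$, such that $1+\frac12A_j\K$ and $1+\frac12B_j\K'$ are invertible on $Y$ for $j=1,2$. Write the inverses as $1+S_j$ and $1+S_j'$, and put
\begin{equation}\label{Hinf}
H=G_\lambda+\frac1{4\lambda}\sum e^{(p)}(x)c_{pq}e_*^{(q)}(y)
+\frac1{4\overline\lambda}\sum e^{(\overline p)}(x)c'_{pq}e_*^{(\overline q)}(y).
\end{equation}
As $|\lambda|\to\infty$, in the operator norm from $EY$ to $EZ$,
\begin{equation}\label{Has}
\begin{gathered}
H=\frac1{4\lambda}e\K e^{-1}+\frac1{4\overline\lambda}\overline e\K'\overline e^{-1}+o(|\lambda|^{-1}),\\
\partial H=\tfrac14e\K e^{-1}+o(1),\qquad \db H=\tfrac14\overline e\K'\overline e^{-1}+o(1).
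\end{gathered}
\end{equation}
For large $|\lambda|$ the operators $1+W_jH$ are invertible on $EY$, and
\begin{equation}\label{inv}
(1+W_jH)^{-1}=1+eS_je^{-1}+\overline eS_j'\overline e^{-1}+o(1).
\end{equation}
\end{proposition}

{\bf Proof.} We apply Proposition \ref{rank} to $K=\frac12A\db^{-1}$. Let $\mathcal E$ consist of the products of $A$ with vector polynomials in $z$, and let $\mathcal E^*$ consist of the row polynomials in $w$.

If $f$ violates (i), then $v=\db^{-1}f$ solves $(2\db+A)v=0$, and $v=0$ by Proposition \ref{CR}. If $\phi\in Z$ violates (ii), then $\phi=\frac12\db^{-1}(\phi A)$ and all the moments $(z^p,\phi A)$ vanish. Again $\phi=0$ by Proposition \ref{CR}. This gives $\K$, and $\K'$ is obtained in the same way.

We have $e^{-1}e^{(p)}=z^p+O(\langle z\rangle^p/|\lambda|)$, and similarly for $e\,e_*^{(q)}$. Also $\partial e_\lambda=\lambda e_\lambda$ and $\db e_\lambda=-\frac{k^2}{4\lambda}e_\lambda$. Together with (\ref{Gas}), these formulas prove (\ref{Has}).

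Put $\varepsilon=\overline e/e$, $K=\frac12A_j\K$ and $K'=\frac12B_j\K'$. Then
$$
e^{-1}(1+W_jH)e=1+K+\varepsilon K'\varepsilon^{-1}+o(1).
$$
The function $\varepsilon$ is a plane wave whose frequency tends to infinity. So multiplication by $\varepsilon^{\pm1}$ tends to zero in the weak operator topology, and
\begin{equation}\label{osc}
\|K_1\varepsilon^{\pm1}K_2\|\to0\quad\mbox{for compact operators }K_1,K_2 .
\end{equation}
The operator above is therefore $(1+K)(1+\varepsilon K'\varepsilon^{-1})+o(1)$. We invert the two factors and use (\ref{osc}) once more to obtain (\ref{inv}). $\blacksquare$

The following theorem of Rellich type holds for every value of the spectral parameter. The truncated weights in its proof come from \cite{FH}.

\begin{proposition}\label{Rellich}
Let $L\in\mathcal A_\omega$ be nonresonant and $\lambda\in\Lambda$. If $u\in E\mathcal R$ solves $Lu=0$ or $L^tu=0$, then $u=0$.
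\end{proposition}

{\bf Proof.} First let $\eta=0$. Elements of $\mathcal R$ are outgoing, which settles the case $Lu=0$. Every $f\in Y$ equals $Lv$ for the tempered function $v=G^+(1+WG^+)^{-1}f$. So a solution of $L^tu=0$ in $\mathcal R$ annihilates $Y$ and is zero.

Now let $\eta\ne0$. It suffices to treat $Lu=0$, since nonresonance will not be used. We show that the decay of $u$ improves. Rotate the coordinates so that $\eta=(t,0)$, and put
$$
r=\Big(\frac{x_1^2}{t^2}+\frac{x_2^2}{k^2+t^2}\Big)^{1/2},\qquad
s=1+\frac{\epsilon r}m,\qquad
\varphi=\eta\cdot x+m\log s,\qquad \mu=\frac\epsilon{rs^2}.
$$
Here $m\ge1$, and $\epsilon>0$ is small. Constants below do not depend on $m$. For $j\ge1$ we have
\begin{equation}\label{phi}
|\nabla^j(m\log s)|\le C_j\,\epsilon\,s^{-1}r^{1-j}.
\end{equation}
Write $e^\varphi L_0e^{-\varphi}=S+D$, where $S=L_0+|\nabla\varphi|^2$ and $D=-2\nabla\varphi\cdot\nabla-\Delta\varphi$. For $v\in C_0^\infty(\{r>R\})$, integration by parts gives
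$$
\|(S+D)v\|^2=\|Sv\|^2+\|Dv\|^2+\int\Big(4\varphi''(\nabla v,\nabla\overline v)+\big(4\varphi''(\nabla\varphi,\nabla\varphi)-\Delta^2\varphi\big)|v|^2\Big)dx .
$$
Let $\beta$ be the value of $\varphi''$ on a unit vector orthogonal to $\nabla\varphi$. Then
$$
\varphi''(\nabla v,\nabla\overline v)=\beta|\nabla v|^2+O\big(|\varphi''|(|Dv|+|\varphi''||v|)|\nabla v|\big),
$$
$$
\int\beta|\nabla v|^2dx=\int\Big(\beta(k^2+|\nabla\varphi|^2)|v|^2-\beta\operatorname{Re}(Sv\cdot\overline v)+\tfrac12\Delta\beta\,|v|^2\Big)dx .
$$
By (\ref{phi}), we have $|\varphi''|^2+|\Delta^2\varphi|+|\Delta\beta|\le C\mu/r$ for $r\ge1$. Moreover
$$
\beta(k^2+|\nabla\varphi|^2)+\varphi''(\nabla\varphi,\nabla\varphi)
=\big(t^2\partial_{x_1}^2+(k^2+t^2)\partial_{x_2}^2\big)\varphi+O(\epsilon\mu)=\mu(1+O(\epsilon)).
$$
The last equality holds because the operator in parentheses acts on functions of $r$ as $\partial_r^2+r^{-1}\partial_r$. Fix $\epsilon$ so that the right-hand side is at least $\mu/2$. It can be chosen uniformly for $t$ in a compact subset of $(0,\infty)$. We obtain
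$$
\|(S+D)v\|^2\ge\tfrac12\|Sv\|^2+2\int\mu|v|^2dx-\frac CR\int\mu(|v|^2+|\nabla v|^2)dx .
$$
Since $|\nabla\mu|\le C\mu$, we also have $\int\mu|\nabla v|^2\le C\int\mu(|v|^2+|Sv|^2)$. Hence, for large $R$,
$$
\int\mu(|v|^2+|\nabla v|^2)dx\le C\|e^\varphi L_0e^{-\varphi}v\|^2 .
$$
As $\mu\ge\epsilon/(4r^3)$, we may replace $L_0$ by $L$ after increasing $R$.

Let $\chi$ be smooth, zero for $r\le R+1$ and one for $r\ge R+2$. By density the estimate applies to $v=e^\varphi\chi u$, which belongs to $\mathcal R$. The right-hand side is then bounded independently of $m$. Letting $m\to\infty$, we find that $\langle x\rangle^{-3/2}e^{\eta\cdot x+\epsilon r}u$ is square integrable. By elliptic regularity, $e^{\eta'\cdot x}u\in\mathcal R$ whenever $|\eta'-\eta|\le\delta$. The number $\delta>0$ is locally uniform in $t\in(0,\infty)$.

Repeating this step, we may assume that $|\lambda|$ is as large as we please. Take $H$ from Proposition \ref{large} and put $f=L_0u=-Wu$. By (\ref{green}), $Hf=u$ and $(1+WH)f=0$. Thus $f=0$ and $u=0$. $\blacksquare$

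\section{Proof of Theorem \ref{main}}

{\bf Step 1: Construction of complex geometric optics solutions.}

We call an admissible kernel $H$ {\it regular at $\lambda$} if $1+W_1H$ and $1+W_2H$ are invertible on $EY$. This is an open condition on $\lambda$.

\begin{proposition}\label{exist}
For each $\lambda\in\Lambda$, some admissible kernel with constant $c_{ab}$ is regular at $\lambda$.
\end{proposition}

{\bf Proof.} It suffices to treat one operator $L$. We apply Proposition \ref{rank} to $K=WG_\lambda$ on $EY$, with $\mathcal E=W\mathcal F_\lambda$ and with $\mathcal E^*$ spanned by the row multiples of the $e_*^{(b)}$.

If $f$ violates (i), then $u=G_\lambda f$ solves $Lu=0$ and lies in $E\mathcal R$ by Proposition \ref{div}. By Proposition \ref{Rellich}, $u=0$, so $f=0$.

Suppose $\phi\in E^{-1}Z$ violates (ii), and write it as a column. Since $(1+WG_\lambda)L_0v=Lv$ for test functions $v$, we have $L^t\phi=0$. The relation $\phi^t(1+WG_\lambda)=0$ and (\ref{kernel}) show that $E\phi$ is tempered. Hence $W^t\phi\in E^{-1}Y$ and $\phi=-G_{-\lambda}W^t\phi$. Also $W^t\phi$ annihilates $\mathcal F_\lambda$. Propositions \ref{div} and \ref{Rellich}, applied at $-\lambda$, give $\phi=0$. $\blacksquare$

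For a regular $H$, define the matrices
$$
\psi_{j,a}=(1+HW_j)^{-1}e^{(a)},\qquad
\psi^*_{j,b}=e_*^{(b)}(1+W_jH)^{-1},\qquad
h_j^{ba}=(e_*^{(b)},W_j\psi_{j,a}).
$$
By (\ref{green}), $\psi_{j,a}$ solves $L_j\psi=0$, and the rows of $\psi^*_{j,b}$ solve the transposed equation. The functions $E^{-1}\psi_{j,a}$ and $E\psi^*_{j,b}$ are tempered, and so are all their $\lambda$-derivatives.

To compare different kernels, we introduce the space of solutions
$$
\mathcal N_j(\lambda)=\{u\in EX:\ u+G_\lambda W_ju\in\mathcal F_\lambda\}
$$
and the asymptotic data of $u\in\mathcal N_j(\lambda)$,
$$
\sigma_j(u)=\Big(u+G_\lambda W_ju,\ \big((e_*^{(b)},W_ju)\big)_b\Big).
$$
Replacing $G_\lambda$ by $H$ in the first component is an invertible linear change of the data that does not depend on $j$. If $H$ is regular, it follows that $\mathcal N_j(\lambda)$ is spanned by the columns of the $\psi_{j,a}$ and that $\sigma_j$ is injective. After this change, the range of $\sigma_j$ is the graph of $h_j$.

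We say that $\lambda$ is {\it matched} if $\sigma_1$ and $\sigma_2$ have the same range. For any regular $H$, this is equivalent to $h_1=h_2$. At a matched point we put
$$
T_\lambda=\sigma_2^{-1}\sigma_1:\mathcal N_1(\lambda)\to\mathcal N_2(\lambda).
$$
This map does not depend on $H$, and $T_\lambda\psi_{1,a}=\psi_{2,a}$ for every regular $H$.

\medskip
{\bf Step 2: Every $\lambda\in\Lambda$ is matched.}

We have
$$
u_j^\infty(\theta,\theta')=\big(e^{-ik\theta\cdot x},(1+W_jG^+)^{-1}W_je^{ik\theta'\cdot x}\big).
$$
By Proposition \ref{reg}, this is of class $\mathcal M$ in each angle. A smooth function on $S^1$ with infinitely many zeros is flat at some point. Applying Proposition \ref{DC} in each variable in turn, we get $u_1^\infty=u_2^\infty$ on $S^1\times S^1$.

Let $T^0=(1+G^+W_2)^{-1}(1+G^+W_1)$, which is bounded on $X$. We claim that for every tempered solution $u$ of $L_1u=0$,
\begin{equation}\label{T0}
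L_2T^0u=0,\qquad T^0u-u\in\mathcal R .
\end{equation}
Indeed, $u+G^+W_1u$ is a tempered solution of the Helmholtz equation. So it equals $\int e^{ik\theta'\cdot x}d\nu(\theta')$ for a distribution $\nu$ on $S^1$, and $L_2T^0u=0$. At the point $k\theta$, the Fourier transforms of $W_1u$ and $W_2T^0u$ are $\int u_j^\infty(\theta,\theta')d\nu(\theta')$ with $j=1$ and $j=2$, and these agree. Division by $k^2-|\xi|^2$ shows that $T^0u-u=G^+(W_1u-W_2T^0u)$ belongs to $\mathcal R$. This proves (\ref{T0}).

Fix a ray $\lambda=te^{i\vartheta}$ and suppose that some point on it is not matched. Let $t_0\ge k/2$ be the infimum of the corresponding values of $t$. By Proposition \ref{exist}, there is a kernel with constant $c_{ab}$ that is regular on an interval around $t_0$. By Propositions \ref{DC} and \ref{reg}, each function
$$
h_1^{ba}-h_2^{ba}=\big(\psi^*_{2,b},(W_1-W_2)\psi_{1,a}\big)
$$
is of class $\mathcal M$ there. We show that it is flat at $t_0$.

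If $t_0>k/2$, it vanishes to the left of $t_0$. If $t_0=k/2$, Leibniz' rule expresses its derivatives at $t_0$ as sums of terms $(\phi,(W_1-W_2)u)$. Here $u$ and $\phi$ are $t$-derivatives of $\psi_{1,a}$ and $\psi^*_{2,b}$. They are tempered solutions for $L_1$ and $L_2^t$, because $E=1$ at this point. By (\ref{T0}), each such term equals $(\phi,L_2(T^0u-u))=0$.

Thus $h_1=h_2$ on the whole interval, which contradicts the choice of $t_0$. Every $\lambda$ is matched.

We also note that
\begin{equation}\label{bdry}
T_\lambda=T^0\quad\mbox{on }\mathcal N_1(\lambda),\qquad \lambda\in\partial\Lambda .
\end{equation}
To see this, put $v=T^0u-u\in\mathcal R$. Then $W_1u-W_2T^0u=L_0v$, and (\ref{green}) gives $\sigma_2(T^0u)=\sigma_1(u)$.

\medskip
{\bf Step 3: The integral identity.}

A family $u\in\mathcal N_j(\lambda)$ is called {\it smooth} if $E^{-1}W_ju$ is a smooth $Y$-valued function and $u^0=u+G_\lambda W_ju$ is locally a finite combination of the $e^{(a)}$ with smooth coefficients. The map $T_\lambda$ preserves smooth families, since locally
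$$
T_\lambda u=(1+HW_2)^{-1}(u+HW_1u).
$$
Let $D$ denote differentiation in $\operatorname{Re}\lambda$ or $\operatorname{Im}\lambda$. Then
\begin{equation}\label{diff}
\begin{gathered}
Du+G_\lambda W_jDu=Du^0-(DG_\lambda)W_ju,\\
(e_*^{(b)},W_jDu)=D(e_*^{(b)},W_ju)-(De_*^{(b)},W_ju).
\end{gathered}
\end{equation}
The polynomial factors produced by differentiating $E$ are absorbed by the spare decay in (\ref{decay}). By (\ref{dG}), the kernel of $DG_\lambda$ is a combination of $e^{(0)}(x)e_*^{(0)}(y)$ and its conjugate. Hence $Du$ is again a smooth family in $\mathcal N_j(\lambda)$. Moreover, (\ref{diff}) computes $\sigma_j(Du)$ from the function $\lambda\mapsto\sigma_j(u)$ by a rule that does not depend on $j$. Therefore
\begin{equation}\label{comm}
D\,T_\lambda u=T_\lambda Du .
\end{equation}

From now on, $H$ denotes the kernel (\ref{Hinf}), and $R$ is so large that $H$ is regular for $|\lambda|\ge R-1$. Cover the annulus $k/2\le|\lambda|\le R$ by finitely many relatively open sets carrying regular kernels $H_i$. Choose a subordinate partition of unity $\chi_i$ so that only $H$ is used near $|\lambda|=R$. For $f\in C_0^\infty(\mathbb R^2)$, put
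$$
u_\lambda=\sum_i\chi_i(\lambda)\,H_i(1+W_1H_i)^{-1}f .
$$
Then $L_1u_\lambda=f$ and
$$
u_\lambda+G_\lambda W_1u_\lambda=G_\lambda f+u^0_\lambda ,
$$
where $u^0_\lambda$ is a smooth family in $\mathcal F_\lambda$. Differentiating this relation as in (\ref{diff}), we see that the two components of $du_\lambda$ are smooth families in $\mathcal N_1(\lambda)$. By (\ref{comm}), the one-form $T_\lambda du_\lambda$, with values in $L^2_{loc}(\mathbb R^2)$, is closed on the annulus. Stokes' theorem and (\ref{bdry}) give
\begin{equation}\label{stokes}
\oint_{|\lambda|=R}T_\lambda\,du_\lambda=\oint_{|\lambda|=k/2}T^0du_\lambda=T^0\oint_{|\lambda|=k/2}du_\lambda=0 .
\end{equation}

Near the outer circle we have $du_\lambda=(1+HW_1)^{-1}\,dH\,(1+W_1H)^{-1}f$. By (\ref{dG}) and (\ref{Hinf}),
$$
dH=\frac{d\lambda}{4\lambda}\sum e^{(p)}(x)\gamma_{pq}(\lambda)e_*^{(q)}(y)
+\frac{d\overline\lambda}{4\overline\lambda}\sum e^{(\overline p)}(x)\gamma'_{pq}(\lambda)e_*^{(\overline q)}(y).
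$$
The sums are finite. As $|\lambda|\to\infty$, the coefficients converge to the matrices $\gamma_{pq},\gamma'_{pq}$ defined by
\begin{equation}\label{gamma}
\sum\gamma_{pq}z^pw^q=(z-w)\K,\qquad \sum\gamma'_{pq}\overline z^p\overline w^q=(\overline z-\overline w)\K' .
\end{equation}
Since $f$ is arbitrary, (\ref{stokes}) gives, for $j=2$ and all large $R$,
\begin{equation}\label{key}
\oint_{|\lambda|=R}\Big(\sum\psi_{j,p}(x)\gamma_{pq}(\lambda)\psi^*_{1,q}(y)\frac{d\lambda}\lambda
+\sum\psi_{j,\overline p}(x)\gamma'_{pq}(\lambda)\psi^*_{1,\overline q}(y)\frac{d\overline\lambda}{\overline\lambda}\Big)=0 .
\end{equation}
The same identity holds for $j=1$, because $du_\lambda$ is exact. By elliptic estimates, the functions in (\ref{key}) are continuous in $\lambda$ with values in $C^1_{loc}$. So we may put $y=x$, before or after differentiating once in $x$.

\medskip
{\bf Step 4: Asymptotic formula and derivation of equations (\ref{first}), (\ref{zero}).}

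Put
$$
\alpha_{j,p}=(1+\tfrac12\K A_j)^{-1}z^p,\qquad \alpha^*_{j,q}=w^q(1+\tfrac12A_j\K)^{-1}.
$$
These matrices are $C^1$, grow polynomially, and satisfy
\begin{equation}\label{alpha}
2\db\alpha_{j,p}=-A_j\alpha_{j,p},\qquad 2\db\alpha^*_{j,q}=\alpha^*_{j,q}A_j .
\end{equation}
We have $W_je^{(p)}=2\lambda e(A_jz^p+o_Y(1))$. By (\ref{inv}) and (\ref{osc}),
\begin{equation}\label{as1}
W_j\psi_{j,p}=(1+W_jH)^{-1}W_je^{(p)}=2\lambda e\big(A_j\alpha_{j,p}+o_Y(1)\big).
\end{equation}
We substitute this into $\psi_{j,p}=e^{(p)}-HW_j\psi_{j,p}$ and use (\ref{Has}). The term containing $\K'$ tends to zero by (\ref{osc}). For $\psi^*_{j,q}$ we use (\ref{inv}) and (\ref{osc}) directly. The result is
\begin{equation}\label{as2}
\psi_{j,p}=e\big(\alpha_{j,p}+o_Z(1)\big),\qquad \psi^*_{j,q}=e^{-1}\big(\alpha^*_{j,q}+o_Z(1)\big).
\end{equation}
The solutions with indices $\overline p,\overline q$ have the same asymptotics, with $\overline e,\partial,B_j,\K'$ in place of $e,\db,A_j,\K$. We denote their limits by $\alpha_{j,\overline p}$ and $\alpha^*_{j,\overline q}$.

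We first evaluate the limit for a single operator.

\begin{proposition}\label{diag}
The kernel $\Theta(x,y)=\sum\alpha_{1,p}(x)\gamma_{pq}\alpha^*_{1,q}(y)$ satisfies $\Theta(x,x)=I/\pi$.
\end{proposition}

{\bf Proof.} Write $A=A_1$. The operator $\K_A=\K(1+\frac12A\K)^{-1}$ is a right inverse of $\db+\frac12A$. By (\ref{gamma}), on test functions,
$$
[z,\K_A]=(1+\tfrac12\K A)^{-1}[z,\K](1+\tfrac12A\K)^{-1}=\Theta .
$$
On a small disc, take the invertible solution $\alpha$ from the proof of Proposition \ref{CR}. The operator $\alpha^{-1}\K_A\alpha-\db^{-1}$ maps $L^2$ of the disc to holomorphic functions on it. It therefore has a kernel $b(z,w)$ that is holomorphic in $z$ for almost every $w$. Thus
$$
\alpha(z)^{-1}\Theta(x,y)\alpha(w)=\pi^{-1}I+(z-w)b(z,w).
$$
Put $z=w$ and use the continuity of $\Theta$. $\blacksquare$

Now take $j=2$ and $y=x$ in (\ref{key}). The exponentials cancel in each product. By (\ref{as2}), we may pass to the limit $R\to\infty$ in $L^1_{loc}$. Since $d\overline\lambda/\overline\lambda=-d\lambda/\lambda$ on the circle, we obtain
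\begin{equation}\label{F}
F:=\pi\sum\alpha_{2,p}\gamma_{pq}\alpha^*_{1,q}=\pi\sum\alpha_{2,\overline p}\gamma'_{pq}\alpha^*_{1,\overline q}.
\end{equation}
By (\ref{alpha}), the first expression satisfies $2\db F=FA_1-A_2F$. In the same way, the second satisfies $2\partial F=FB_1-B_2F$. This proves (\ref{first}).

We next check the behavior of $F$ at infinity. Divide $h_1^{qp}=h_2^{qp}$ by $2\lambda$ and use (\ref{as1}). In the limit we get
$$
(w^q,A_2\alpha_{2,p}-A_1\alpha_{1,p})=0\quad\mbox{for all }p,q .
$$
As in Proposition \ref{CR}, it follows that
$$
\alpha_{2,p}-\alpha_{1,p}=-\tfrac12\db^{-1}(A_2\alpha_{2,p}-A_1\alpha_{1,p})=O(|x|^{-m})\quad\mbox{for all }m .
$$
By (\ref{F}) and Proposition \ref{diag}, $F\to I$ at infinity. Along each line, (\ref{first}) is an ordinary differential equation of the form $\dot F=FC_1-C_2F$. Hence $F$ has constant rank, so it is invertible everywhere. Equations (\ref{first}) and (\ref{decay}) also give $|\nabla F|+|\nabla^2F|\le C\rho^4$. Integrating from infinity, we get $|F-I|\le C\rho^3$. Thus (\ref{gauge}) holds.

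The operator $F^{-1}L_2F$ belongs to $\mathcal A_\omega$, is nonresonant, and has the same amplitude as $L_1$. By (\ref{first}), its first-order coefficients are $A_1,B_1$. We replace $L_2$ by this operator and apply the preceding construction to the new pair. It remains to prove that $V=Q_1-Q_2$ vanishes when $A_1=A_2=A$ and $B_1=B_2$.

In this case $\alpha_{j,p}=\alpha_p$ and $\alpha^*_{j,q}=\alpha^*_q$ do not depend on $j$, and the resolvent identity reads
$$
\psi_{2,a}-\psi_{1,a}=H(1+W_2H)^{-1}V\psi_{1,a}.
$$
Put $\beta_p=\K_A(V\alpha_p)$. By (\ref{Has})--(\ref{osc}) and (\ref{as2}),
$$
\partial(\psi_{2,p}-\psi_{1,p})=\tfrac14e\big(\beta_p+o_Z(1)\big),\qquad
\partial(\psi_{2,\overline p}-\psi_{1,\overline p})=\overline e\,o_Z(1).
$$
Subtract the identities (\ref{key}) for $j=2$ and $j=1$, apply $\partial$ in $x$, put $y=x$, and let $R\to\infty$. This gives
$$
\Xi:=\sum\beta_p\gamma_{pq}\alpha^*_q=0\quad\mbox{in }\mathbb R^2 .
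$$
We have $(\db+\frac12A)\beta_p=V\alpha_p$. By (\ref{alpha}) and Proposition \ref{diag},
$$
0=\db\,\Xi+\tfrac12(A\Xi-\Xi A)=V\,\Theta(x,x)=V/\pi .
$$
Hence $V=0$. For the original operators this means $L_1=F^{-1}L_2F$, which includes (\ref{zero}). $\blacksquare$

\end{document}
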